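\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Area}{Area}

\title{The Thompson groups $T_\beta$ with quadratic Dehn function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Thompson group $T_\beta$, whose slopes are the powers of a real number $\beta>1$, has quadratic Dehn function if and only if $\beta$ is an integer or a quadratic integer whose norm satisfies $N(\beta)^2<\beta$. More generally, we compute the Dehn functions of $T_\beta$ and $F_\beta$ for every Pisot number $\beta$.
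\end{abstract}

\maketitle

\section{Introduction}

Thompson's groups $F<T$ consist of the piecewise linear homeomorphisms of the interval and of the circle that have dyadic breakpoints and slopes in $2^{\ZZ}$ and preserve the dyadic numbers; see \cite{CFP} for an introduction. Replacing $2$ by another integer gives the Higman--Thompson groups \cite{Brown}. Bieri and Strebel \cite{BS} and Stein \cite{Stein} went further and allowed real slopes.

Let $\beta>1$ be a real number, let $A=\ZZ[\beta,\beta^{-1}]$, and let $0<\ell\in A$. By a \emph{PL map} we mean an orientation-preserving homeomorphism with finitely many breakpoints, all in $A$, whose pieces have the form $x\mapsto\beta^kx+b$ with $k\in\ZZ$ and $b\in A$. The group $T_{\beta,\ell}$ consists of the PL maps of the circle $S=\RR/\ell\ZZ$, and $F_{\beta,\ell}$ is the stabilizer of $0$. We usually drop $\ell$ from the notation. For integers $\beta$ and $\ell$ these are the Higman--Thompson groups. The best known irrational case is the golden ratio, studied by Cleary \cite{Cleary} and by Burillo, Nucinkis and Reeves \cite{BNR}. For other algebraic slopes see \cite{Molyneux,Tanner}.

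The Dehn function of a finitely presented group bounds the area needed to fill a loop in terms of its length. Guba \cite{Guba} showed that it is quadratic for $F$, and Zhang \cite{Zhang} extended this to all integer slopes. Migliorini \cite{Migliorini} deduced that it is quadratic for $T$, and for $T_{\beta,1}$ whenever $\beta$ is an integer, leaving open the other values of $\ell$. Recently Weis \cite{Weis} gave polynomial bounds for the homological filling functions of all Higman--Thompson groups. We know of no published computation of the Dehn function for an irrational slope.

We determine exactly how far Migliorini's theorem extends in this family.

\begin{maintheorem}\label{A}
The group $T_{\beta,\ell}$ is finitely presented with quadratic Dehn function if and only if $\beta$ is an integer, or a quadratic algebraic integer whose norm satisfies $N(\beta)^2<\beta$.
\end{maintheorem}

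In particular, all the Higman--Thompson circle groups and the golden ratio group have quadratic Dehn function.

Theorem \ref{A} comes from two more precise results. Suppose that $\beta$ is an algebraic integer whose other conjugates lie in the closed unit disc, and write their largest modulus as $\beta^{-a}$. If $\beta\in\ZZ$, put $a=1$. Then $0\le a\le1$, and $\beta$ is called a \emph{Pisot number} if $a>0$ and a \emph{Salem number} if $a=0$.

\begin{maintheorem}\label{B}
If $\beta$ is a Pisot number, then $T_{\beta,\ell}$ and $F_{\beta,\ell}$ are finitely presented, and their Dehn functions are equivalent to
\[
D(n)=\begin{cases}n^2&\text{if }a>\frac12,\\ n^2\log n&\text{if }a=\frac12,\\ n^{3-2a}&\text{if }a<\frac12.\end{cases}
\]
\end{maintheorem}

\begin{maintheorem}\label{C}
Suppose that $\beta$ is not a Pisot number and that $T_{\beta,\ell}$ is finitely presented. Then its Dehn function is at least cubic if $\beta$ is a Salem number, and at least exponential otherwise.
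\end{maintheorem}

To obtain Theorem \ref{A}, note that a Pisot number of degree $d\ge2$ satisfies $1\le|N(\beta)|\le\beta^{1-a(d-1)}$, with equality on the right if $d=2$. So $a>\frac12$ forces $d=2$, and in degree two it is equivalent to $N(\beta)^2<\beta$.

For example, the real root of $x^3-x-1$ gives $n^2\log n$, and $\beta=1+\sqrt3$ gives the exponent $1+2\log2/\log\beta\approx2.38$. The larger roots of $x^2-tx+q$ with $\sqrt t<q<t-1$ give the exponents $1+2\log q/\log\beta$, which are dense in $[2,3]$.

\subsection{Strategy of the proof}

As in \cite{Migliorini}, we push a loop into the stabilizer of some points of the circle. We do so repeatedly, cutting the circle into shorter and shorter arcs.

Let $g_0,\dots,g_n$ be a loop. To every arc $I$ we associate a loop supported on $I$, by putting each arc $g_t(I)$ in a normal form. For irrational $\beta$, even a generator that is affine on $g_t(I)$ may change this normal form. We randomize the construction so that this happens with probability $O(|g_t(I)|^a)$. After $j$ rounds of cutting there are about $2^j$ loops, of expected length about $2^{-aj}n$. Using the quadratic Dehn function of $T$, we show that a cut has quadratic cost. Summing $2^j(2^{-aj}n)^2$ over $j\le\log n$ gives $D(n)$.

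For the lower bound we take two elements, each with about $n$ small bumps, and conjugate one of them by the $n$-th power of an irrational rotation so that the bumps interleave. The area of the commutator is detected by Galois conjugates of the germs at pairs of points.

Several tools are classical. The normal form is a Cartesian tree \cite{Vuillemin} with random priorities, as in \cite{SA}, built on the cut-and-project sets of a Pisot number \cite{Meyer}. Averaging is a familiar way of finding fillings, and is used for Thompson's groups in \cite{Weis}. The subdivision in Lemma \ref{bumps} is in the spirit of \cite{Lind}, and the exponential bound adapts the usual argument for the geometry Sol \cite[Chapter 8]{Epstein}.

\subsection{Structure of the paper}

Section \ref{s-prelim} introduces charts, which replace tree diagrams. We construct their normal form in Section \ref{s-normal}, and prove the estimate needed for a single cut in Section \ref{s-nests}. Section \ref{s-upper} contains the upper bounds and Section \ref{s-lower} the lower bounds. Section \ref{s-remarks} lists what we leave open.

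\section{Preliminaries}\label{s-prelim}

We write $X\lesssim Y$ or $X=O(Y)$ if $X\le CY$, where $C$ depends only on $\beta$, $\ell$ and choices made once and for all. We put $\log^+=\max(0,\log_2)$.

Let $G$ be a finitely generated group and $n_0$ a large integer. The \emph{area} of a loop in the Cayley graph is the least number of cells of a van Kampen diagram whose relators have length at most $n_0$, or $\infty$ if there is none. We will increase $n_0$ finitely many times; this never increases areas. Let $\delta_G(n)$ be the largest area of a loop of length at most $n$. If $\delta_G$ takes finite values, then $G$ is finitely presented and $\delta_G$ is its Dehn function. As usual, $f\preccurlyeq g$ means $f(n)\le Cg(Cn+C)+Cn+C$, and $f,g$ are equivalent if $f\preccurlyeq g\preccurlyeq f$. The groups $F_\beta$ and $T_\beta$ contain $\ZZ^2$, so they are not hyperbolic, and their Dehn functions are at least quadratic.

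A sequence with bounded steps is regarded as a path, by inserting geodesics. The \emph{cost} of replacing a path by another is the area of the loop that they form. Moving each of $n$ vertices a bounded distance costs $O(n)$.

We use the following two results.

\begin{theorem}[\cite{Migliorini}]\label{T}
Thompson's group $T$ has quadratic Dehn function.
\end{theorem}

\begin{theorem}[{\cite[Theorem A4.1]{BS}}]\label{BS}
There is a PL map between two compact intervals with endpoints in $A$ and positive lengths if and only if their lengths are congruent modulo $(\beta-1)A$.
\end{theorem}

Until Section \ref{s-lower}, all points lie in $A$ or in its image in $S$. Intervals in $\RR$ and arcs in $S$ are closed and have such endpoints, and $|J|$ denotes the length of $J$. The circle cut open at $p$ counts as an arc, denoted by $S_p$.

Assume that $\beta$ is an algebraic integer, so that $A/(\beta-1)A$ is finite. Choose a \emph{model} interval in each of the finitely many PL equivalence classes, one of them being $[0,\ell]$. A \emph{chart} of an arc or interval $J$ is a PL map from a model onto $J$. The \emph{transition} between two charts $e,e'$ of $J$ is $e^{-1}e'$.

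For each ordered pair of models, fix a chart of their concatenation. If $x,y$ are charts of consecutive arcs, this defines a chart $x*y$ of the union. The product commutes with composition by PL maps, but need not be associative. We also allow an \emph{empty chart} at each point, which is neutral for $*$.

Let $\Sigma$ be a finite symmetric set of transitions that contains those between $(x*y)*z$ and $x*(y*z)$. Call two charts \emph{adjacent} if they have the form $x*(c*y)$ and $x*(c'*y)$, where $c^{-1}c'\in\Sigma$ and $x,y$ may be empty. Only finitely many transitions occur between adjacent charts. Let $d$ be the resulting path metric on the charts of an arc, possibly with infinite values. It is invariant under PL maps, so it depends only on the transition.

\begin{lemma}\label{trees}
The product is Lipschitz in each variable. Suppose moreover that the nodes of a binary tree with $N$ leaves carry charts, and that each inner node is within distance $K\ge1$ of the product of its children. Then the root is within distance $O(KN)$ of every bracketed product of the leaves.
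\end{lemma}

\begin{proof}
First suppose that every inner node equals the product of its children. Traverse the tree, keeping an expression $L*(U*R)$, where initially $U$ is the root and $L,R$ are empty. If $U=U'*U''$, pass to $L*(U'*(U''*R))$. If $U$ is a leaf, pass to $(L*U)*R$ and continue with the first factor of $R$. Each step is an adjacency or an equality, and after $O(N)$ steps the leaves are bracketed from the left. So any two bracketings are at distance $O(N)$.

In particular $(x*(c*y))*z$ is at bounded distance from $x*(c*(y*z))$, and similarly on the other side. Hence the product is Lipschitz. For a general tree, opening a node in the traversal therefore takes $O(K)$ additional steps.
\end{proof}

The conclusion persists if each leaf is moved by at most $K$, because this only changes $K$ by a constant factor.

The charts of $S_0$ are the elements of $F_\beta$, and the charts of all the arcs $S_p$ are the elements of $T_\beta$. If the arcs of $x$ and $y$ together make up the circle, then $(x*y)^{-1}(y*x)$ lies in a fixed finite subset of $T_\beta$. Thus, in a left-invariant word metric, rebracketing or cyclically permuting a product of boundedly many charts moves it a bounded distance.

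\section{A normal form for charts}\label{s-normal}

In Sections \ref{s-normal}--\ref{s-upper}, $\beta$ is a Pisot number. Let $\sigma_i$ be the complex embeddings of $A$ other than the inclusion, and write $|\sigma_i(\beta)|=\beta^{-a_i}$, so that $a_i\ge a$. For $y\in A$ put $\nu(y)=\inf\{j\in\ZZ:\beta^jy\in\ZZ[\beta]\}$, possibly $-\infty$, and define the \emph{norm}
\[
\norm y=\max\Bigl(\beta^{a\nu(y)},\ \max_i|\sigma_i(y)|^{a/a_i}\Bigr).
\]
It is positive for $y\ne0$, and satisfies $\norm{y\pm y'}\le\norm y+\norm{y'}$ and $\norm{\beta y}=\beta^{-a}\norm y$. The norm of a point of $S$ is that of its representative in $[0,\ell)$.

\begin{lemma}\label{lattice}
The following hold.
\begin{enumerate}
\item For every $K$ there are finitely many $y\in A$ with $|y|^a\norm y\le K$, up to multiplication by powers of $\beta$.
\item An arc or interval of length $\lambda$ has an interior point of norm $O(\lambda^{-a})$.
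\item Of two distinct points at distance at most $\lambda$, one has norm $\gtrsim\lambda^{-a}$. Hence an arc or interval of length $O(\theta^{-1/a})$ contains $O(1)$ points of norm $O(\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inclusion and the $\sigma_i$ embed $\ZZ[\beta]$ as a lattice in $\RR\times W$, where $W$ is a Euclidean space. For (1), rescale so that $|y|\in[1,\beta)$; then $y$ lies in a bounded subset of a fixed lattice $\beta^{-c}\ZZ[\beta]$. For (2), every point of $\RR\times\{0\}$ is at bounded distance from the lattice. This gives the claim for one large $\lambda$, and we rescale.

In $\RR$, (3) follows from (1) applied to the difference. In $S$ the norm of the difference may change by $\norm\ell$. This is harmless, since one of the two points is nonzero and so has norm $\gtrsim1$.
\end{proof}

Give the points $x\in S$ independent random \emph{weights} $\omega(x)$, uniform in $[1,2]$. Let $I$ be an arc or the whole circle. A \emph{view} of $I$ is a PL map $f$ from $I$ into $\RR$ or into $S$. The \emph{priority} of $x\in I$ is
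\[
P_f(x)=\omega(x)\norm{fx}.
\]
Almost surely, distinct points have distinct priorities in every view. The \emph{split point} $x$ of an arc $J\subseteq I$ is its interior point of least priority. By Lemma \ref{lattice} it exists, and
\begin{equation}\label{split}
\norm{fx}\lesssim|fJ|^{-a}.
\end{equation}
It divides $J$ into two \emph{halves}. The \emph{nodes} of $J$ are $J$, its halves, their halves, and so on. A subarc is a node of $J$ if and only if those of its endpoints that are interior to $J$ have lower priority than its split point. An arc is a \emph{tile} if both endpoints have lower priority than its split point.

Choose a \emph{standard chart} of every interval, equivariantly under the maps $x\mapsto\beta^kx+b$, taking the identity for $[0,\ell]$. If $J$ is a tile, then $0\in S$ is not interior to $fJ$, so we may regard $fJ$ as an interval. We let $\kappa_f(J)$ be the pullback by $f$ of its standard chart. If $J$ is not a tile and has halves $J_1,J_2$, we put
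\[
\kappa_f(J)=\kappa_f(J_1)*\kappa_f(J_2).
\]
The recursion ends, because it only splits at points of lower priority than some endpoint of $J$. The chart $\kappa_f(J)$ is our normal form. It does not change when a real-valued view is multiplied by $\beta$.

\begin{lemma}\label{depth}
Let $z\in J$. The subarcs of $J$ containing $z$ have altogether $O(1+\log^+(\theta|fJ|^a))$ split points $x$ with $\norm{fx}\le\theta$.
\end{lemma}

\begin{proof}
If $\norm{fx}\in[r,2r]$, then $fx$ is within $O(r^{-1/a})$ of $fz$ by \eqref{split}. By Lemma \ref{lattice}(3) there are $O(1)$ such points for each $r$, and $O(1)$ points of norm at most $|fJ|^{-a}$.
\end{proof}

Call two views $f,f'$ of $I$ \emph{neighbours}, with constant $C_0$, if $|fI|,|f'I|\le C_0$ and there is a set $B\subset I$ of at most $C_0$ points such that:
\begin{itemize}
\item $B$ contains every point that $f$ or $f'$ sends to $0\in S$;
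\item the points of $fB$ and $f'B$ have norm at most $C_0$;
\item on each component of $I\setminus B$ we have $f'=\beta^kf+b$ with $|k|,\norm b\le C_0$.
\end{itemize}
The constant $C_0$ will always be bounded. Note that $1+\norm{fx}$ and $1+\norm{f'x}$ are comparable for all $x\in I$.

\begin{lemma}\label{finite}
Let $J$ be a tile for $f$, with halves $J_1,J_2$. The transition from $\kappa_f(J)$ to $\kappa_f(J_1)*\kappa_f(J_2)$ lies in a fixed finite set. If $f'$ is a neighbour of $f$, the transition from $\kappa_f(J)$ to $\kappa_{f'}(J)$ lies in a finite set depending only on $C_0$.
\end{lemma}

\begin{proof}
The endpoints and the split point of $J$ have images of norm $O(|fJ|^{-a})$. In the second case the same holds for the points of $B$. It also holds for the split points used in $\kappa_{f'}(J)$, since each has lower $f'$-priority than an endpoint of $J$. Applying Lemma \ref{lattice}(1) to differences, we see that the $f$-images of these points form one of finitely many configurations, up to the maps $x\mapsto\beta^kx+b$. The configuration, the slopes of $f'f^{-1}$ and a bracketing determine the transition.
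\end{proof}

We include in $\Sigma$ these transitions for $C_0=\beta$. We also include the transitions between $e$ and $\kappa_{e^{-1}}(J)$, for all charts $e$ of arcs $J$. These are finitely many, since each model contains finitely many points of bounded norm.

Let $p$ divide $J$ into $J'$ and $J''$. The nodes of $J$ that contain $p$ in their interior form a finite chain. Let $x_0<\dots<x_k$ be their distinct left endpoints, and put $x_{k+1}=p$. For $j\ge i+2$ the split point of $[x_i,x_j]$ is $x_{i+1}$, which has lower priority than $x_j$. So
\begin{equation}\label{comb}
\kappa_f[x_i,x_j]=\kappa_f[x_i,x_{i+1}]*\kappa_f[x_{i+1},x_j],
\end{equation}
and symmetrically to the right of $p$. Thus $\kappa_f(J')*\kappa_f(J'')$ is a bracketed product of the normal forms of the halves that hang off the chain. Lemmas \ref{trees} and \ref{depth} give
\begin{equation}\label{cut}
d\bigl(\kappa_f(J),\kappa_f(J')*\kappa_f(J'')\bigr)\lesssim1+\log^+\bigl(\norm{fp}\,|fJ|^a\bigr).
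\end{equation}

\begin{lemma}\label{fg}
The metric $d$ takes finite values. The groups $F_\beta$ and $T_\beta$ are finitely generated.
\end{lemma}

\begin{proof}
It suffices to join $\kappa_f(J)$ to $\kappa_{f'}(J)$ for two real-valued views. By \eqref{cut} we may subdivide $J$, so we may assume that $f'=\beta^kf+b$. Cutting at all points below a large priority, we may also assume that $J$ is an arbitrarily short tile for $f$. After rescaling both views, we then have $|fJ|\in[1,\beta)$ and $f'=f+b'$ with $\norm{b'}\le1$. The two charts are now adjacent by the choice of $\Sigma$.

Hence $F_\beta$ is finitely generated. So is $T_\beta$, because every chart of $S_p$ is at finite distance from some $x*y$ such that $y*x$ is a chart of $S_0$.
\end{proof}

We now compare the normal forms in two neighbouring views $f,f'$ of $I$. Fix a set $Z\subset I$ of at most three points, containing the endpoints of $I$ if it has any. Put
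\[
\lambda=|fI|,\qquad \eta=\lambda^a+\#(B\cap\operatorname{int}I).
\]
Unless stated otherwise, priorities and split points refer to $f$.

An arc $J\subseteq I$ that meets $Z$ is \emph{bad} if its interior meets $B$, or if $P_f$ and $P_{f'}$ order differently its split point and some other point of $J$. Let $\Theta$ be the supremum of the priorities of the split points of bad arcs. The \emph{defect} of $(f,f',Z)$ is
\[
m=1+\log^+(\Theta\lambda^a).
\]
If no arc is bad, we put $\Theta=-1$ and $m=0$.

\begin{lemma}\label{probability}
We have $\EE[2^{m/2}\mathbf 1_{m>0}]\lesssim\eta$. This also holds conditionally on the weights of the endpoints of $I$.
\end{lemma}

\begin{proof}
Let $J$ be bad, with split point $x$. If its interior meets $B$, then $\norm{fx}=O(1)$ and $\eta\ge1$. Otherwise, let $y\in J$ be ordered differently with respect to $x$ in the two views. If $y\in B$, then $x$ has lower priority than $y$ in one view, so again $\norm{fx}=O(1)$; in this case Lemma \ref{lattice}(3) gives $\lambda\gtrsim1$. So these two kinds of arcs contribute $O(\eta)$ to the expectation.

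In the remaining case $x$ and $y$ lie in one component of $I\setminus B$. There $\beta^{ak}P_{f'}=P_f+O(1)$, and hence
\begin{equation}\label{tie}
\bigl|\omega(x)\norm{fx}-\omega(y)\norm{fy}\bigr|=O(1).
\end{equation}
Let $\theta=\max(\norm{fx},\norm{fy})$. Then $\theta\lesssim1+\norm{fx}$, so $\lambda^{-a}\lesssim\theta\lesssim|fJ|^{-a}$. Thus $fx$ and $fy$ lie within $O(\theta^{-1/a})$ of $fZ$. For each integer $j$, necessarily bounded below, this leaves $O(1)$ pairs $(x,y)$ with $\theta\lambda^a\in[2^j,2^{j+1})$, and the list of pairs does not depend on the weights.

Given all weights except $\omega(x)$, the event \eqref{tie} has probability $O(1/\theta)=O(\lambda^a2^{-j})$. As $x$ is not an endpoint of $I$, both claims follow by summing $2^{j/2}\lambda^a2^{-j}$ over $j$.
\end{proof}

Call an arc \emph{stable} if it meets $Z$, its split point has priority greater than $\Theta$, and its endpoints outside $Z$ have lower priority than its split point. A stable arc is not bad.

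\begin{lemma}\label{step}
Let $J\subseteq I$ be an arc.
\begin{enumerate}
\item If $J$ is stable, then it has the same halves in both views, each half is stable or disjoint from $Z$, and $\kappa_f$ and $\kappa_{f'}$ agree on $J$ and on its halves.
\item If each endpoint of $J$ lies in $Z$ or has priority at most $\Theta$, then $d(\kappa_f(J),\kappa_{f'}(J))\lesssim m^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As $J$ is not bad, $f'$ is an affine function of $f$ on $J$, the split points agree, and $J$ is a tile in both views or in neither. A half that meets $Z$ is stable, and a half that misses $Z$ is a tile in both views. Standard charts are equivariant, so the claim follows by induction along the recursion.

(2) If $m=0$ then $J$ is stable, so let $m>0$. Follow the recursion for $\kappa_f(J)$, but stop at arcs whose split point has priority greater than $\Theta$. Every arc that gets split contains an endpoint of $J$, as the other nodes are tiles. By Lemma \ref{depth} we obtain $O(m)$ pieces. Each is a tile or is stable, so its two normal forms are at bounded distance, by Lemma \ref{finite} and (1).

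By Lemma \ref{trees}, $\kappa_f(J)$ is within $O(m)$ of the product of the $f'$-normal forms of the pieces, bracketed from the right. Merge these one at a time, from the left. The dividing points have norm $O(1+\Theta)$ in the view $f'$, so each merge has length $O(m)$ by \eqref{cut}.
\end{proof}

\section{Nests}\label{s-nests}

The inequality \eqref{cut} bounds the distance needed to cut one chart. We now bound the area needed to cut all the charts of a loop. Fix a finite symmetric generating set of $T_\beta$ that contains the transitions between adjacent charts of $S_0$.

We first transfer Theorem \ref{T} to $T_\beta$. Let $x_1,\dots,x_N$ be charts, possibly empty, of consecutive arcs that make up the circle, and treat them as distinct letters. Suppose that every bracketing $U$ of a string of cyclically consecutive letters is given a chart $\langle U\rangle$ of the corresponding arc, so that
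\[
\langle x_i\rangle=x_i,\qquad d\bigl(\langle(UV)\rangle,\langle U\rangle*\langle V\rangle\bigr)\le1.
\]
A bracketing is \emph{full} if it uses all $N$ letters; its value is then an element of $T_\beta$. Two full bracketings are \emph{$K$-close} if they are built from the same $K$ or fewer sub-bracketings.

\begin{lemma}\label{bracketings}
For fixed $K$, the values of a closed sequence of $n$ consecutively $K$-close full bracketings form a loop of area $O(n^2)$, uniformly in $N$.
\end{lemma}

\begin{proof}
Partition $\RR/\ZZ$ into $N$ standard dyadic intervals, one for each letter, and mark a non-dyadic real number in each. A full bracketing $U$ is a binary tree, so it defines another standard dyadic partition. Let $\iota(U)\in T$ send this partition affinely to the fixed one, respecting the letters. If $U,U'$ are $K$-close, then $\iota(U)^{-1}\iota(U')$ has a tree diagram with at most $K$ leaves. So $\iota$ turns our sequence into a loop of length $O(n)$ in $T$.

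Conversely, for $h\in T$, the images under $h$ of all the standard dyadic intervals group the marks into a full bracketing $U_h$, and $U_{\iota(U)}=U$. If $s\in T$ has a tree diagram with $k$ leaves, then $U_h$ and $U_{hs}$ are $k$-close. By Lemma \ref{trees}, the map $h\mapsto\langle U_h\rangle$ from $T$ to $T_\beta$ is Lipschitz, with a uniform constant. Apply it to a van Kampen diagram given by Theorem \ref{T}.
\end{proof}

A \emph{nest} of height $h$ consists of charts $c_0,\dots,c_h$ and $l_i,r_i$ for $1\le i\le h$, such that
\[
d\bigl(c_i,\ l_i*(c_{i-1}*r_i)\bigr)\le1,
\]
together with a chart $e$ of the arc complementary to that of $c_h$. Empty charts are allowed. We call $c_0$ the \emph{core}, $(l_i,c_i,r_i)$ the $i$-th \emph{level}, and $e$ the \emph{exterior}. There are three kinds of \emph{moves}:
\begin{itemize}
\item replacing $e$ by an adjacent chart;
\item a \emph{pop}, which deletes level $h$ and replaces $e$ by $r_h*(e*l_h)$;
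\item a \emph{push}, which is the inverse of a pop.
\end{itemize}
Let $L_0,R_0$ be empty, and put $L_i=l_i*L_{i-1}$, $R_i=R_{i-1}*r_i$ and $\tilde c_i=L_i*(c_0*R_i)$. A nest determines two elements of $T_\beta$,
\[
\Phi=c_h*e,\qquad\Psi=\tilde c_h*e.
\]
A move changes each by a bounded amount, and they agree at height zero.

\begin{proposition}\label{nests}
If $\pi$ is a closed path of $n$ moves through nests of height at most $H\ge1$, then $\Area(\Phi\pi)\le\Area(\Psi\pi)+O((n+H)H)$.
\end{proposition}

\begin{proof}
Let $\Delta(n)$ be the largest cost of replacing $\Phi\pi$ by $\Psi\pi$, over the paths $\pi$ of at most $n$ moves that begin and end at height zero. We show that $\Delta(n)=O(n^2)$. This suffices: in a closed path, insert after every $H$ moves a backtrack that pops all levels and pushes them again. This gives $\lceil n/H\rceil$ paths, each of cost at most $\Delta(3H)$.

Fix a large integer $q$ and let $n\ge q$. Divide a path into $q$ pieces of at most $2n/q$ moves, and insert the same backtracks. Consider one of the $q$ resulting paths, and let $k$ be the least height in its original piece. Write it as $\pi_-\pi_0\pi_+$, where $\pi_-$ consists of $k$ pushes and $\pi_+$ of $k$ pops. Then $\pi_0$ has $O(n/q)$ moves, begins and ends at height $k$, and does not alter the levels up to $k$.

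Along $\pi_0$, define $L',R'$ like $L_h,R_h$ but using only the levels above $k$. The charts $\xi=R'*(e*L')$ form a path of charts of the arc complementary to that of $c_k$. It runs from the first exterior $e_-$ of $\pi_0$ to the last one $e_+$.

Regarding $c_k$ as the core, we can replace $\Phi\pi_0$ by the path $c_k*\xi$ at cost $\Delta(Cn/q)+O(n)$. Here and below $C$ is independent of $q$.

Next, $L_k,\dots,L_h$ form a nest with core $L_k$, empty right pieces and exterior $c_0*(R_h*e)$. A move of $\pi_0$ amounts to boundedly many moves of this nest. So, at the same cost, we can replace the factor $L_h$ of $\Psi\pi_0$ by $L'*L_k$. In the same way we replace $R_h$ by $R_k*R'$. Up to bounded distance, this turns $\Psi\pi_0$ into $\tilde c_k*\xi$.

It remains to treat $\pi_\pm$. Use the letters $l_k,\dots,l_1,c_0,r_1,\dots,r_k,e_\pm$, and the bracketings $U_0=c_0$ and $U_i=(l_i(U_{i-1}r_i))$. Put $\langle U_i\rangle=c_i$, and evaluate every other bracketing as the product of the values of its two parts. The traversal in Lemma \ref{trees} joins $U_k$ to the bracketing that defines $\tilde c_k$ in $O(k)$ steps. Evaluating it gives a path $\zeta$ of length $O(k)$ from $c_k$ to $\tilde c_k$, independent of $e_\pm$. Up to bounded distance, the loop formed by $\Phi\pi_\pm$, $\Psi\pi_\pm$ and $\zeta*e_\pm$ consists of the values of $O(k)$ consecutively $6$-close bracketings. By Lemma \ref{bracketings} it has area $O(n^2)$.

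Finally, the products $\zeta*\xi$ fill the rectangle between $c_k*\xi$ and $\tilde c_k*\xi$ with area $O(n^2)$. Adding over the pieces,
\[
\Delta(n)\le3q\,\Delta(Cn/q)+O(qn^2).
\]
Take $q\ge6C^2$, and $n_0$ so large that $\Delta(q)$ is finite. Then $\Delta(n)=O(n^2)$ by induction.
\end{proof}

\section{The upper bound}\label{s-upper}

Write $\delta=\delta_{T_\beta}$. Consider a loop with vertices $g_t^{-1}$, where $g_0=g_n=1$ and $g_{t+1}=s_tg_t$ for generators $s_t$. The maps $g_t$ and $g_{t+1}$ are neighbouring views of $S$. As the exceptional set $B_t$ we take the preimage under $g_t$ of the set consisting of $0$, $s_t^{-1}(0)$ and the breakpoints of $s_t$. For an arc $I$ put $b_t(I)=\#(B_t\cap\operatorname{int}I)$ and
\[
\mu(I)=\sum_{t<n}\bigl(|g_tI|+b_t(I)\bigr),\qquad w(I)=\sum_{t<n}\bigl(|g_tI|^a+b_t(I)\bigr).
\]
We have $\mu(I)\lesssim n$, so H\"older's inequality gives
\begin{equation}\label{holder}
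\mu(I)\lesssim w(I)\lesssim n^{1-a}\mu(I)^a.
\end{equation}

Let $\gamma_I$ be the loop that joins the charts $\kappa_{g_t}(I)$ by geodesics for $d$, chosen by a fixed rule. We regard it as a loop in $T_\beta$ by multiplying it by a fixed chart of the complementary arc. Its area does not depend on that chart. Its length $|\gamma_I|$ depends only on the weights in $I$. By Lemmas \ref{probability} and \ref{step}, $\EE|\gamma_I|\lesssim w(I)$, even conditionally on the weights of the endpoints.

Our homotopies leave some short loops unfilled. To keep track of them, call a random quantity an \emph{error of size $v$} if it is at most $X+\sum_j\delta(Cm_j^2)$, where $X$ and the $m_j$ are nonnegative and
\[
\EE\Bigl[X+\sum_{j:\,m_j>0}2^{m_j/2}\Bigr]\lesssim v.
\]
Sizes add when errors are added.

\begin{proposition}\label{cutting}
Every arc $I$ with $\mu(I)\ge1$ can be divided, independently of the weights, into arcs $I',I''$ with $\mu(I'),\mu(I'')\le\frac56\mu(I)$, so that
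\[
\Area(\gamma_I)\le\Area(\gamma_{I'})+\Area(\gamma_{I''})+\text{an error of size }w(I)^2.
\]
Moreover, the area of the original loop is at most $\Area(\gamma_{S_0})$ plus an error of size $n^2$.
\end{proposition}

\begin{proof}
For each $t$, choose a point of $I$ whose image under $g_t$ lies in the middle third of $g_tI$ and has norm $O(|g_tI|^{-a})$. Give it mass $|g_tI|$, and give mass one to each point of $B_t\cap\operatorname{int}I$. Divide $I$ at a median $p$ of all these masses, chosen among the points that carry them. At least half of the total mass lies at $p$ or to its right, and each such point contributes at most two thirds of its mass to $\mu(I')$. So $\mu(I')\le\frac56\mu(I)$, and likewise for $I''$.

The number $\log(1+\norm{g_tp}\,|g_tI|^a)$ is bounded for some $t$. From $t$ to $t+1$ it changes by $O(|g_tI|^a)$ if $b_t(I)=0$, and by $O(1)$ otherwise. So it is always $O(w(I))$.

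For the view $g_t$, form a nest with empty core at $p$, in which $c_1,\dots,c_h$ are the normal forms of the nodes of $I$ that contain $p$ in their interior. The $l_i,r_i$ are the normal forms of the halves hanging off this chain, or are empty. The exterior is a fixed chart $o$. By Lemma \ref{depth} the height is $O(w(I))$, and by \eqref{comb}
\[
\Phi=\kappa_{g_t}(I)*o,\qquad\Psi=\bigl(\kappa_{g_t}(I')*\kappa_{g_t}(I'')\bigr)*o.
\]

Let $Z$ consist of $p$ and the endpoints of $I$, and let $m_t$ be the defect of $(g_t,g_{t+1},Z)$ on $I$.

\emph{Claim.} The nests at times $t$ and $t+1$ are joined by $O(m_t^2)$ moves, through nests of height $O(w(I))$.

Let $J$ be the largest node of the first nest whose split point has priority greater than $\Theta$, or let $J=\{p\}$ if there is none. In the former case $J$ is stable. Its endpoints compare in the same way with its split point in both views, so it is also a node for $g_{t+1}$. By Lemma \ref{step}(1), the two nests agree up to $J$. If $m_t=0$, then $J=I$ and we are done.

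The endpoints of $J$ that are interior to $I$ have priority at most $\Theta$. In either nest, every node above $J$ contains one of them in its interior. By Lemma \ref{depth} there are $O(m_t)$ such nodes, and we pop them all. Let $J_-,J_+$ be the parts of $I$ to the left and right of $J$. By \eqref{comb} and Lemma \ref{trees}, the exteriors are now within $O(m_t)$ of $\kappa_f(J_+)*(o*\kappa_f(J_-))$, for $f=g_t$ and $f=g_{t+1}$ respectively. By Lemma \ref{step}(2) they are at distance $O(m_t^2)$. This proves the claim.

We obtain a closed path of nests, of expected length $O(w(I))$ by Lemma \ref{probability}. By Proposition \ref{nests}, passing from its $\Phi$-image to its $\Psi$-image has expected cost $O(w(I)^2)$.

The $\Phi$-image differs from $\gamma_I$ by loops of length $O(m_t^2)$, one for each $t$. By Lemma \ref{step}(2), the $\Psi$-image differs in the same way from the loop that advances alternately along $\gamma_{I'}$ in the first factor and along $\gamma_{I''}$ in the second. These short loops give an error of size $w(I)$.

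Steps in different factors commute. So we can separate $\gamma_{I'}$ from $\gamma_{I''}$ at cost $O((1+|\gamma_{I'}|)(1+|\gamma_{I''}|))$. The two lengths are independent given the weights of $Z$, so this cost has expectation $O(w(I)^2)$. This proves the first statement.

For the second, use the same argument with views of the whole circle, $p=0$ and $Z=\{0\}$. The nest at time $t$ is formed in the arc $S_{q_t}$, where $q_t=g_t^{-1}(0)$, and has empty exterior. If $q_t=0$, it has height zero and exterior $\kappa_{g_t}(S_0)$ instead. The nodes of $S_{q_t}$ are exactly the tiles for $g_t$, so a stable node is again a node in both views. Heights are $O(n)$, since $\norm{g_t(0)}$ grows at most exponentially.

The point $q_t$ has priority zero, so it is the split point of every arc that contains it in its interior. Hence $\Phi=g_t^{-1}$, while $\Psi$ is $\kappa_{g_t}(S_0)$ up to exchanging two factors. For the same reason, after popping down to $J$, the exterior is within $O(m_t)$ of the normal form of the arc complementary to $J$. Lemma \ref{step}(2) applies to that arc, so the claim holds and we conclude as before.
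\end{proof}

\begin{lemma}\label{affine}
If $\mu(I)<1$, then $\Area(\gamma_I)$ is an error of size $n+n^{2-2a}$.
\end{lemma}

\begin{proof}
No $B_t$ meets the interior of $I$. So $g_t|_I$ lifts to an affine view with values in $[0,\ell]\subset\RR$, which is a neighbour of $g_t|_I$. Multiply the lift by a power of $\beta$ to get a view $f_t$ with $|f_tI|\in[1,\beta)$. These views all have the same slope, so $f_t=f_0+y_t$ with $y_t\in A$. We have $y_0=y_n=0$ and $\norm{y_{t+1}-y_t}\lesssim|g_tI|^a$.

It follows that all the $y_t$ lie in a fixed lattice $\Lambda=\beta^{-c}\ZZ[\beta]$. Their images in the Euclidean space $W$ of Lemma \ref{lattice} form a loop of length $O(w(I))=O(n^{1-a})$. Fill this loop with $O(n+n^{2-2a})$ triangles of bounded diameter: $O(n)$ triangles reduce it to a polygon with $O(n^{1-a})$ bounded sides, which we cone off and subdivide. Every point of $W$ is at bounded distance from the image of $\Lambda$, so we may assume that all vertices come from elements $y\in\Lambda$.

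Adjacent vertices then differ by elements of bounded norm, so the corresponding views $f_0+y$ are neighbours. Attach a collar of $n$ squares that leads to the views $g_t|_I$. Send each view $f$ to $\kappa_f(I)$ and each edge to a geodesic. By Lemma \ref{step}(2), each face becomes a loop of length $O(m^2)$, where $m$ is the largest defect of its edges. The result follows from Lemma \ref{probability}.
\end{proof}

\begin{proposition}\label{upper}
Both $\delta_{T_\beta}(n)$ and $\delta_{F_\beta}(n)$ are $O(D(n))$, and $\delta_{T_\beta}\preccurlyeq\delta_{F_\beta}$.
\end{proposition}

\begin{proof}
Starting from $S_0$, apply Proposition \ref{cutting} until all arcs have $\mu<1$. The function $\mu$ is superadditive and drops by a factor $\frac56$ at each cut. So $O(n/2^j)$ of the arcs that occur have $\mu\in[2^j,2^{j+1})$, for each $j\ge0$, and there are $O(n)$ final arcs. By \eqref{holder} and Lemma \ref{affine}, the area of our loop is an error of size
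\[
n^2+\sum_{1\le2^j\lesssim n}\frac n{2^j}\,n^{2-2a}\,2^{2aj}+n\bigl(n+n^{2-2a}\bigr)\lesssim D(n).
\]
Hence, for some choice of the weights, the area is at most $X+\sum_j\delta(Cm_j^2)$, where $X+\sum_j2^{m_j/2}\lesssim D(n)\lesssim n^3$.

In particular $m_j=O(\log n)$, so $\delta(n)\le C'n^3(1+\delta(C'\log^2n))$, where $C'$ does not grow with $n_0$. We have $\delta(n)\le1$ for $n\le n_0$. If $n_0$ is large enough, induction gives $\delta(n)\le n^4$ for all $n$. But then $\delta(Cm^2)\lesssim2^{m/2}$, and the same estimate gives $\delta(n)\lesssim D(n)$.

Now take a loop of length $n$ in $F_\beta$, and fill it in $T_\beta$ with $O(D(n))$ cells. Apply the map $g^{-1}\mapsto\kappa_g(S_0)$, which is a retraction of $T_\beta$ onto $F_\beta$. By Lemmas \ref{probability} and \ref{step}, the area of the loop in $F_\beta$ is an error of size $D(n)$, with $\delta_{F_\beta}$ in place of $\delta$. The preceding paragraph then gives $\delta_{F_\beta}(n)\lesssim D(n)$.

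Finally, $\gamma_{S_0}$ is a loop in $F_\beta$ of expected length $O(n)$, and we now know that an error of size $n^2$ has expectation $O(n^2)$. By Proposition \ref{cutting} and Markov's inequality, $\delta_{T_\beta}(n)\lesssim n^2+\delta_{F_\beta}(Cn)$. The last claim follows, as $\delta_{F_\beta}$ is at least quadratic.
\end{proof}

\section{The lower bounds}\label{s-lower}

Now let $\beta>1$ be any real number for which $T_\beta$ is finitely presented. We read words from right to left, so edges join $g$ to $sg$. Near a real number $x\in[0,\ell)\setminus A$, write $g\in T_\beta$ as $y\mapsto g'(x)(y-z_g(x))$, using coordinates in $[0,\ell)$. Then $z_g(x)\in A$, and
\begin{equation}\label{cocycle}
z_{hg}(x)=z_g(x)+\frac{z_h(gx)}{g'(x)}.
\end{equation}

Define the \emph{signed area} of a closed polygon $(X_t,Y_t)$ in $\CC^2$ as $\sum_t(X_tY_{t+1}-X_{t+1}Y_t)$. It is invariant under translations, and it vanishes if the polygon lies in a complex line. For any map $T_\beta\to\CC^2$, the signed area of the image of a loop is the sum of those of the cells of a van Kampen diagram.

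\begin{lemma}\label{bumps}
Let $\beta$ be a Pisot or Salem number. For every $N\ge1$, the circle has a partition into arcs of length between $\ell/(12N)$ and $\ell/(4N)$, each supporting a nontrivial element, such that the product of any set of these elements has word length $O(N)$. Up to affine changes of coordinates, the elements come from a finite list independent of $N$.
\end{lemma}

\begin{proof}
By rounding coefficients, every $y\in\ZZ[\beta]$ can be written as $y_1+y_2$, with $y_i\in\ZZ[\beta]$ and all conjugates of $y_i-y/2$ bounded by a constant $C_1$. Normalize lengths by powers of $\beta$ so that they lie in $[K,\beta K)$. Here $K\ge6C_1$ is so large that the normalization of $\ell$ lies in $\ZZ[\beta]$.

The decomposition $y=y_1+y_2$ divides an interval of normalized length $y$ into two parts, each at least a third of it. Renormalizing $y_i$ multiplies it by a nonnegative power of $\beta$, which does not increase its other conjugates. So these stay bounded when we iterate from $[0,\ell]$, and only finitely many normalized lengths occur. Stop dividing an arc once it is shorter than $\ell/(4N)$. Choose one nontrivial element for each normalized length.

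Give all the arcs in this binary tree affinely equivariant charts. Finitely many transitions occur at the inner nodes, and applying our elements at the leaves gives finitely many more. Include them all in $\Sigma$. Let $e$ be the root chart, $c$ a product of the leaves, and $u$ a product of our elements. By Lemma \ref{trees}, the distances $d(e,c)=d(ue,uc)$ and $d(c,uc)$ are $O(N)$. So $u$ has word length $O(N)$.
\end{proof}

\begin{proposition}\label{polynomial}
Let $\beta$ be a Pisot or Salem number. Then $\delta_{T_\beta}\succcurlyeq n^{3-2a}$ if $a<\frac12$, and $\delta_{T_\beta}\succcurlyeq n^2\log n$ if $a=\frac12$.
\end{proposition}

\begin{proof}
Choose an embedding $\sigma\colon A\to\CC$ with $|\sigma(\beta)|=\beta^{-a}$, so that $|\sigma(1/g'(x))|=g'(x)^a$. Given a loop and $x<y$, let $\Omega(x,y)$ be the signed area of its image under $g\mapsto(\sigma z_g(x),\sigma z_g(y))$.

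Let $B$ be the finite set consisting of $0$, and of the breakpoints and preimages of $0$ of all subwords of relators. By \eqref{cocycle}, a cell based at $g$ contributes $O(g'(x)^ag'(y)^a)$ to $\Omega(x,y)$. If no point of $g^{-1}B$ lies between $x$ and $y$, then $z_h(gx)=z_h(gy)$ for all these subwords $h$. The polygon of the cell then lies in a line and contributes zero. Therefore
\begin{equation}\label{flux}
|\Omega(x,y)|\lesssim\sum_{(g,p)}g'(x)^a\,g'(y)^a\,\mathbf 1_{x<p<y}.
\end{equation}
Here $g$ runs over the base vertices of the cells of a minimal diagram and $p\in g^{-1}B$, so the number of terms is at most a constant times the area.

We now construct the loop. Add the rotation $\rho(x)=x+\beta\ell$ to the generators. In coordinates, $\rho^k(x)=x+k\beta\ell-j\ell$ with $j=k\beta+O(1)$. Hence
\[
\sigma z_{\rho^k}(x)=k\alpha+O(1),\qquad\alpha=\sigma(\ell)(\beta-\sigma(\beta))\ne0.
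\]
Let $N=\lfloor\varepsilon n\rfloor$ for a small constant $\varepsilon>0$, and divide $[0,\ell]$ into $2N$ equal blocks. In block $2i-1$ choose an arc $U_i$ of the partition of Lemma \ref{bumps}. In block $2i$ choose an arc $V_i$ such that $\rho^nV_i$ belongs to that partition. Let $u$ and $v$ be words of length $O(N)$ for the products of the elements supported on the $U_i$ and on the $\rho^nV_i$, respectively. The supports of $u$ and $\rho^{-n}v\rho^n$ are disjoint, so
\[
\rho^{-n}v^{-1}\rho^n\,u^{-1}\,\rho^{-n}v\rho^n\,u
\]
is a null-homotopic word of length $O(n)$.

Let $L(x)$ be the total distance travelled by $\sigma z(x)$ along the four subwords $u^{\pm1},v^{\pm1}$. A step from $g$ contributes $O(g'(x)^a)$, and $\int (g')^a\le\ell$. So $\int L\lesssim N$. Put
\[
U_i^*=\{x\in U_i:u'(x)\ne1,\ L(x)\le CN\},\qquad V_i^*=\{y\in V_i:v'(\rho^ny)\ne1,\ L(y)\le CN\}.
\]
For a large $C$, independent of $\varepsilon$, at least nine tenths of the indices $i$ are \emph{good}, meaning that both sets have measure $\gtrsim1/N$.

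Let $x\in U_i^*$ and $y\in V_j^*$ with $i\le j$. Put $s=\sigma(1/u'(x))$ and $s'=\sigma(1/v'(\rho^ny))$; these lie in a finite set that does not contain $1$. By \eqref{cocycle}, along the four powers of $\rho$ the polygon stays within $O(1)$ of segments with displacements
\[
n\alpha(s,1),\qquad-n\alpha(s,s'),\qquad n\alpha(1,s'),\qquad-n\alpha(1,1).
\]
The rest of the polygon has length $O(N)$. Hence
\[
\Omega(x,y)=n^2\alpha^2(s-1)(1-s')+O(nN),
\]
and $|\Omega(x,y)|\gtrsim n^2$ if $\varepsilon$ is small.

If $a<\frac12$, integrate \eqref{flux} over $0<y-x\le\ell/N$. The good indices contribute $\gtrsim n^2/N$ on the left. By H\"older's inequality, the integral of $(g')^a$ over an interval of length $\ell/N$ is $O(N^{a-1})$. So each term on the right contributes $O(N^{2a-2})$, and the area is $\gtrsim n^2N^{1-2a}\gtrsim n^{3-2a}$.

If $a=\frac12$, integrate \eqref{flux} against $1/(y-x)$. Since $\sqrt{g'}$ has $L^2$-norm $\sqrt\ell$, Hilbert's inequality bounds each term on the right by $\pi\ell$. For every $k\le N/2$ there are $\gtrsim N$ indices $i$ such that $i$ and $i+k$ are both good. So the left side, and hence the area, is
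\[
\gtrsim n^2\sum_{1\le k\le N/2}N\cdot\frac1{N^2}\cdot\frac Nk\gtrsim n^2\log n.\qedhere
\]
\end{proof}

Propositions \ref{upper} and \ref{polynomial}, with the general quadratic lower bound, prove Theorem \ref{B}. The case $a=0$ of Proposition \ref{polynomial} and the next proposition prove Theorem \ref{C}.

\begin{proposition}
If $\beta$ is neither a Pisot nor a Salem number, then $\delta_{T_\beta}$ is at least exponential.
\end{proposition}

\begin{proof}
There are absolute values on $\mathbb Q(\beta)$ with $|\beta|_+<1<|\beta|_-$, where $|\cdot|_-$ is non-archimedean or comes from a complex embedding $\sigma$ other than the inclusion. For transcendental $\beta$, use two complex embeddings. For algebraic $\beta$, the hypothesis gives $|\cdot|_-$ and the product formula gives $|\cdot|_+$.

The set $A\cap[0,1)$ is unbounded for $|\cdot|_-$. In the non-archimedean case, consider $\beta^k-\lfloor\beta^k\rfloor$. Otherwise consider $k\beta-\lfloor k\beta\rfloor$, whose image under $\sigma$ is $k(\sigma(\beta)-\beta)+O(1)$. Choose $y_0\in A\cap[0,1)$ with $|y_0|_-$ large, and put $d_j=\lfloor\beta y_j\rfloor$ and $y_{j+1}=\beta y_j-d_j$. The $d_j$ are bounded, so $|y_j|_-$ grows exponentially. Fix $r>1$ such that $|y_n|_-\ge r^{2n}$ and $|\beta^{-n}|_+\ge r^{2n}$ for all $n$.

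Rescale so that $\ell>4\beta$. By Theorem \ref{BS}, the following maps extend to elements of $T_\beta$, which we add to the generators: $\tau(x)=x+1$ and $\tau_0(x)=x+y_0$ on $[0,3]$, and $E_d(x)=\beta x-d$ on $[d/\beta,3]$, for integers $0\le d\le\beta$. Put $M=E_{d_{2n-1}}\cdots E_{d_n}$ and
\[
P=E_0^{-n}\tau E_0^n,\qquad Q=E_{d_{n-1}}\cdots E_{d_0}\tau_0E_0^{-n},\qquad P'=M^{-1}\tau M.
\]
Then $Q$ is the translation by $y_n$ on $[0,2]$. The words $P$ and $P'$ act as the translation by $\beta^{-n}$, on $[0,\beta^{-n}]$ and on $[y_n,y_n+\beta^{-n}]$ respectively. So $w=Q^{-1}(P')^{-1}QP$ is the identity on $[0,\beta^{-n}]$.

Fix a nontrivial element $u_0$ supported in $[0,1]$, and $x_0\in(0,1)\setminus A$ with $z_{u_0}(x_0)\ne0$. Put $u=E_0^{-2n}u_0E_0^{2n}$ and $x=\beta^{-2n}x_0$. The word $u^{-1}w^{-1}uw$ is null-homotopic and has length $O(n)$. With $\chi(t)=\min(1,\max(0,t-1))$, consider the map
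\[
g\longmapsto\bigl(\chi(r^{-n}|z_g(x)|_+),\ \chi(r^{-n}|z_g(x)|_-)\bigr).
\]
By \eqref{cocycle}, a step from $g$ changes $z_g(x)$ by $O(1)$ in $|\cdot|_-$ if $g'(x)\gtrsim1$, and by $O(1)$ in $|\cdot|_+$ if $g'(x)\lesssim1$. So on each cell one coordinate varies by $O(r^{-n})$, and the cell has signed area $O(r^{-n})$.

Along $w$, the value $z(x)$ passes through $0$, $-\beta^{-n}$, $-\beta^{-n}-y_n$, $-y_n$ and $0$. The slope is at least $1$ along $P$ and $(P')^{-1}$, and at most $1$ along $Q^{\pm1}$. So, for large $n$, the image of $w$ runs once around the boundary of the unit square, and has signed area $2$.

After $u$, the value is $\beta^{-2n}z_{u_0}(x_0)$. Along $w^{-1}$ the slope is $O(\beta^n)$, so this value changes by $O(n|\beta|_+^{-n})$ in $|\cdot|_+$. The image of $w^{-1}$ is therefore a closed polygon with first coordinate $1$, and has signed area zero. Finally, the image of $u^{-1}$ retraces that of $u$. The whole loop has signed area $2$, so its area is $\gtrsim r^n$.
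\end{proof}

\section{Final remarks}\label{s-remarks}

Theorem \ref{C} gives only lower bounds, and we do not discuss here which of those groups are finitely presented. For Salem numbers it is natural to ask whether the formula $n^{3-2a}$ remains exact at $a=0$. Our upper bound does not apply, because rescaling no longer contracts all the other conjugates.

The proof of Proposition \ref{upper} changes behaviour when $1/a$ crosses $2$. This resembles the role of conformal dimension two for contracting self-similar groups in \cite{MNZ}, although we use no result of that theory.

We prove nothing about Thompson's group $V$, whose Dehn function is conjectured to be quadratic and is at most sextic by \cite{Lorrain}. Our argument uses the fact that the image of an arc is an arc, so that a cut involves a single chain of nodes. In $V$, the image of an arc may have many components.

\end{document}
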